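\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\SU}{\operatorname{SU}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Uniform spectral gap estimates for compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectral gap of a left-invariant Laplacian on a compact simple Lie group is determined, up to a universal factor, by one explicit representation. The factor depends neither on the metric nor on the group. For the classical groups, it is enough to test polynomials of degree four in the matrix entries. The result also covers abelian products, sub-Laplacians, and random walks along connected subgroups. We discuss consequences for homogeneous spaces and for random quantum circuits of arbitrary architecture.
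\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper concerns estimates for the \textbf{spectral gap} of a compact Lie group which are uniform in two senses: over all left-invariant geometries on the group, and over the group itself.

Let $G$ be a compact connected Lie group with Lie algebra $\g$. All Haar measures below have total mass one. We consider operators on $L^2(G)$ of the form
\begin{equation}\label{L-def}
L=-\sum_i X_i^2+\sum_j w_j(I-P_{H_j}),\qquad P_Hf(x)=\int_Hf(xh)\,dh.
\end{equation}
Here both sums are finite, the $X_i$ are left-invariant vector fields, $w_j\ge0$, and the $H_j$ are closed \emph{connected} subgroups. The first sum gives the Laplacian of an arbitrary left-invariant Riemannian or sub-Riemannian metric. The second includes Kac's walk and local random quantum circuits.

The operator $L$ acts in every finite-dimensional unitary representation $\sigma$ of $G$. Let $\lambda(\sigma)$ be its least eigenvalue on the orthogonal complement of the $G$-invariant vectors. By the Peter--Weyl theorem, the spectral gap of $L$ is
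\[
\lambda_1(L)=\inf\{\lambda(\pi):\pi\text{ irreducible and nontrivial}\}.
\]
The difficulty in estimating it is that infinitely many representations compete.

For a left-invariant Riemannian metric, Li \cite{Li} proved that $\lambda_1\operatorname{diam}^2$ is bounded below by a universal constant. Eldredge, Gordina and Saloff-Coste obtained a matching upper bound from uniform volume doubling, for all left-invariant metrics on $\SU(2)$ \cite{EGS1} and on compact quotients of $\SU(2)\times\mathbb R^n$ \cite{EGS2}. They conjectured the same for every compact connected Lie group; see \cite{Lau2,Sou} for further families of metrics. However, the constant in any such estimate must grow with the group, since $\lambda_1\operatorname{diam}^2$ is of order $N^2$ already for the bi-invariant metric on $\SU(N)$. So the diameter cannot determine the gap on groups of large dimension. We show that another quantity does.

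Suppose that $[\g,\g]$ is simple. Let $V=\mathbb C^N$ be its defining representation if it is classical, and its adjoint representation if it is exceptional. Then $G$ acts by conjugation on
\[
W=\End(V\otimes V).
\]
Let $\lambda_{\mathrm{ab}}$ be the gap of the operator induced by $L$ on the torus $G/[G,G]$, with $\lambda_{\mathrm{ab}}=\infty$ if this torus is trivial.

\begin{theo}\label{main}
There is a universal constant $c>0$ such that, for every compact connected Lie group $G$ with $[\g,\g]$ simple, and every operator $L$ of the form \eqref{L-def},
\[
c\min\big(\lambda(W),\lambda_{\mathrm{ab}}\big)\le\lambda_1(L)\le\min\big(\lambda(W),\lambda_{\mathrm{ab}}\big).
\]
In particular, $c\lambda(W)\le\lambda_1\le\lambda(W)$ for every left-invariant metric on every compact simple Lie group.
\end{theo}

For $\SU(N)$, $\SO(N)$ and $\Sp(N)$, this says that a Poincar\'e inequality for quartic polynomials implies one for all functions, with a loss that does not depend on $N$.

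One cannot replace $W$ by $\End(V)$, since the proper subgroup $\SO(N)\subset\SU(N)$, $N\ge3$, fixes no traceless matrix. Nor can one allow disconnected subgroups in \eqref{L-def}, since the binary icosahedral group has the same invariants in $W$ as $\SU(2)$. We do not treat groups with several simple factors, and we make no attempt to compute $c$.

The model for statements of this kind is Aldous' conjecture on random transpositions, proved by Caputo, Liggett and Richthammer \cite{CLR}. For Lie groups, the qualitative fact that a proper subalgebra is detected by a tensor square is known; see \cite{ZZ}. The quantitative results we know of concern particular groups or particular operators. Lauret \cite{Lau1} computed the gap of every left-invariant metric on $\SU(2)$. The gap of Kac's walk is attained by a quartic polynomial \cite{CCL,Mas}, and Alon and Puder \cite{AP} study statements of Aldous type for certain walks on unitary groups. For local random circuits, Brand\~ao, Harrow and Horodecki \cite{BHH} bounded the gap on polynomials of degree $t$ with a loss polynomial in $t$. Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHH} gave a bound independent of $t$. The closest earlier work is that of Baer and Haah \cite{BH}, who obtain gaps independent of both degree and dimension for specific ensembles. Theorem~\ref{main} assumes no structure on the $X_i$ or the $H_j$.

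Our method is to turn an eigenvector of high degree into one of lower degree. We write it as a tensor, discard most of the factors, and apply a nonlinear function to the resulting positive matrix. This must be repeated an unbounded number of times, so the main issue is to make the losses summable. The inequality behind each step combines one of Wigner--Yanase \cite{WY} and Araki--Yamagami \cite{AY} with the Stroock--Varopoulos argument. We also use a form of de Bruijn's identity, and we undo the effect of discarding factors by analytic continuation, in the spirit of \cite{MS}.

The paper is organized as follows. Section~\ref{s.reduction} reduces the problem to classical groups of large rank. In Section~\ref{s.statement} we state three estimates and deduce Theorem~\ref{main} from them. Section~\ref{s.trace} collects some trace inequalities. Two of the three estimates are proved in Section~\ref{s.ends}, and the third, which lowers the degree, in Sections~\ref{s.discard} and~\ref{s.descent}. Section~\ref{s.consequences} gives applications.

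\section{Reduction to the classical groups}\label{s.reduction}

The upper bound in Theorem~\ref{main} is immediate, and for the lower bound we may assume $\lambda(W)>0$. The letters $c,C$ stand for positive universal constants and may change from line to line.

\begin{notation}
Representations are finite-dimensional and unitary. The group acts on operators by conjugation, and operators carry the Hilbert--Schmidt inner product. We write $\Tr$ for the trace and $\tr$ for the normalized trace. A \emph{state} is a positive operator with $\Tr$ equal to one. The \emph{reduced states} of a unit vector $f$ in a tensor product are the partial traces of $ff^*$.

Let $\E(f,f')=\operatorname{Re}\langle Lf,f'\rangle$ and $\E(f)=\E(f,f)$, so that
\begin{equation}\label{E-form}
\E(f)=\sum_i\lim_{s\to0}\frac{\|e^{sX_i}f-f\|^2}{s^2}+\sum_j\frac{w_j}2\int_{H_j}\|hf-f\|^2\,dh .
\end{equation}
Note that $L$ commutes with all intertwiners. Let $(g_s)$ be the process on $G$ with generator $-L$, started at the identity. In any representation, $g_s$ and $g_s^{-1}$ both have expectation $e^{-sL}$.
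\end{notation}

Let $\gamma(\infty)$ be the infimum of $\lambda(\pi)$ over the nontrivial irreducible representations of the adjoint group $\Ad G$.

\begin{lem}\label{adjoint}
If $\pi$ is irreducible and $\dim\pi\ge2$, then $\gamma(\infty)\le4\lambda(\pi)$.
\end{lem}

\begin{proof}
Let $f$ be a unit vector with $\E(f)=\lambda(\pi)$. The center acts trivially on $\End(V_\pi)$. The operator $F=ff^*-I/\dim\pi$ is orthogonal to the invariants, and $\|F\|^2\ge1/2$. Moreover $\|gF-F\|^2=2-2|\langle gf,f\rangle|^2\le2\|gf-f\|^2$, so $\E(F)\le2\lambda(\pi)$.
\end{proof}

The one-dimensional representations account for $\lambda_{\mathrm{ab}}$. It therefore suffices to prove
\begin{equation}\label{goal}
\gamma(\infty)\ge c\lambda(W).
\end{equation}
Both sides depend only on the images of the $X_i$ and $H_j$ in the adjoint group. These images can be lifted to any finite cover, taking identity components of the lifted subgroups. So from now on $\g$ is simple, and $G$ is whichever connected group with this Lie algebra is convenient.

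\begin{notation}
Let $n=\dim\g$, and give $\g$ the norm defined by minus the Killing form. Let $\Delta_0=-\sum_ee^2$ be the Casimir operator, where $e$ runs over an orthonormal basis. Write $\E_0$ for its quadratic form and $\kappa(\pi)$ for its value on an irreducible $\pi$. By Schur's lemma,
\begin{equation}\label{second-moment}
\tr\big(\pi(Y)^*\pi(Y)\big)=\kappa(\pi)|Y|^2/n .
\end{equation}
The Killing metric has Ricci curvature $1/4$, so $\kappa(\pi)\ge1/4$ for nontrivial $\pi$, by Lichnerowicz's theorem. We call $Y\in\g$ \emph{minimal} if it is shortest among the elements with the same value of $\Ad e^Y$.
\end{notation}

We have $\lambda(W)\le\lambda(\g\otimes\g)\le\lambda(\g)$, since each of these representations contains the next. The following lemma is the only place where connectedness of the $H_j$ is needed.

\begin{lem}\label{path}
For every $\varepsilon>0$ there is $c_\varepsilon>0$, depending only on $\varepsilon$, with the following property. Let $f$ be a unit vector in a representation of $\Ad G$, with $Lf=\lambda f$ and $\lambda\le c_\varepsilon\lambda(\g)$. Then for each $r\in[0,1]$ there is a minimal $Y$ with $|Y|^2=rn$ and $\|e^Yf-f\|\le\varepsilon$.
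\end{lem}

\begin{proof}
Let $T=2/\lambda(\g)$. Then $\EE\tr\Ad g_T\le e^{-2}$. Markov's inequality for $1+\tr\Ad g_T$ shows that $\tr\Ad g_T\le1/2$ with probability at least $1/5$.

The process $M_s=e^{\lambda s}g_sf$ is a martingale with $\EE\|M_T-f\|^2=e^{2\lambda T}-1$. Whenever $g_s$ jumps by an element of $H_j$, join $g_{s-}$ to $g_s$ by a path in $g_{s-}H_j$. Along this path the image of $f$ moves by at most $2\|(I-P_{H_j})f\|$. The squares of these bounds, summed over the jumps before time $T$, have expectation at most $4\lambda T$.

If $c_\varepsilon$ is small, Doob's inequality now gives a continuous path in $G$ along which $\|xf-f\|\le\varepsilon$, from the identity to a point with $\tr\Ad x\le1/2$. Since $1-\tr\Ad e^Y\le|Y|^2/(2n)$, the endpoint is at distance at least $\sqrt n$ from the identity in $\Ad G$. Take a point of the path at distance $\sqrt{rn}$.
\end{proof}

\begin{lem}\label{fixed-group}
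There is $c(n)>0$ such that $\gamma(\infty)\ge c(n)\lambda(\g\otimes\g)$.
\end{lem}

\begin{proof}
Put $\gamma=\lambda(\g\otimes\g)$ and $\varepsilon^2=1/(128n)$. Let $\pi$ be a nontrivial irreducible representation of $\Ad G$, and $f$ a unit eigenvector with eigenvalue $\lambda=\lambda(\pi)$. We may assume $\lambda\le c_\varepsilon\gamma$. Take $Y$ from Lemma~\ref{path} with $\kappa(\pi)|Y|^2=1/4$, so that $\|\pi(Y)\|\le1/2$. The quadratic form $Q(X)=\|\pi(X)f\|^2$ then satisfies
\[
Q(\Ad_gY)^{1/2}\le2\|ge^Yg^{-1}f-f\|\le2\varepsilon+4\|gf-f\|.
\]
Since $Q$ is nonnegative and has trace $\kappa(\pi)$, we get
\[
\tfrac14\big(n^{-1}-e^{-\gamma s}\big)\le\EE Q(\Ad_{g_s}Y)\le8\varepsilon^2+64\lambda s .
\]
The choice $s=\gamma^{-1}\log(2n)$ gives the result.
\end{proof}

Thus \eqref{goal} holds for any finite list of Lie algebras. Until the end of Section~\ref{s.descent}, the group $G$ is $\SU(N)$, $\SO(N)$ or $\Sp(N/2)$, acting on $V=\mathbb C^N$, and $N$ exceeds a sufficiently large universal constant.

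\section{Statement of spectral estimates}\label{s.statement}

\begin{notation}
Weights are written in the usual coordinates, in $\mathbb Z^N/\mathbb Z(1,\dots,1)$ for $\SU(N)$ and in $\mathbb Z^{\lfloor N/2\rfloor}$ otherwise. The \emph{degree} $|\pi|$ of an irreducible representation is the $\ell^1$ norm of its highest weight, using the quotient norm for $\SU(N)$. For $t\ge2$, let
\[
\gamma(t)=\min\{\lambda(\pi):\pi\text{ a nontrivial irreducible representation of }\Ad G,\ |\pi|\le t\}.
\]
In a product $V_1\otimes\dots\otimes V_t$, each factor is $V$ or, in the case of $\SU(N)$, possibly $\overline V$. Let $E_{ab}$ be the orthogonal projection onto the invariants of $V_a\otimes V_b$. A tensor is \emph{traceless} if it is killed by every $E_{ab}$.
\end{notation}

We need some standard facts, for which \cite{GW} is a general reference.

\begin{lem}\label{facts}
Let $\pi$ be irreducible of degree $t$.
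\begin{enumerate}
\item If $\pi$ occurs in $\alpha\otimes\beta$, then $t\le|\alpha|+|\beta|$.
\item $V_\pi$ embeds in the traceless tensors of a product $V_1\otimes\dots\otimes V_t$. Its highest weight vector is $\bigotimes_iv_i$, where $v_i$ is a wedge product of $k_i\le N/2$ orthonormal weight vectors of $V$ or $\overline V$, and $\sum k_i=t$. In the orthogonal and symplectic cases these $k_i$ vectors span an isotropic subspace. Moreover $\kappa(\pi)\ge t/4$.
\item $\kappa(V)=\frac12+O(1/N)$. Each nontrivial constituent of $V_a\otimes V_b$ has $\kappa=1+O(1/N)$ and dimension at least $N^2/3$. The projection $E_{ab}$ has rank at most one.
\item If $t\le N^{1/4}$, then $\dim\pi\ge N^{t/2}$.
\item On the traceless tensors with fewer than $N/2$ factors, the commutant of $G$ is spanned by the permutations of equal factors.
\item If $Y$ is minimal, its operator norm on $V$ is at most $4$.
\end{enumerate}
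\end{lem}

\begin{proof}
(1) holds because all weights lie in the convex hull of the Weyl orbit of the highest weight. For (2), cut the highest weight into columns. The tensors are traceless by (1). The Killing product of a column of length $k\le N/2$ with the sum of the positive roots is
\[
\frac{k(N-k)}{2N},\qquad\frac{k(N-k-1)}{2(N-2)},\qquad\frac{k(N-k+1)}{2(N+2)}
\]
in the three cases, and each is at least $k/4$. This gives the bound on $\kappa(\pi)$. Item (3) follows from the usual decompositions of $V\otimes V$ and $V\otimes\overline V$. For (4), the representation has a weight with $t$ coordinates equal to $\pm1$ and the rest zero. Its Weyl orbit has at least $\binom{\lfloor N/2\rfloor}{t}$ elements. Item (5) follows from the first fundamental theorem of invariant theory, since the remaining generators of the commutant involve a contraction. Finally, if $Y$ had an eigenvalue of modulus greater than $4$, shifting it by a full turn would shorten $Y$ without changing $\Ad e^Y$. (For $\SU(N)$ we then subtract the trace; otherwise we shift the opposite eigenvalue as well.)
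\end{proof}

We can now state the three estimates. The first two lose a constant factor and are used once each. The third has a small loss and is iterated.

\begin{pro}\label{log-degree}
$\gamma(C\log N)\le C\gamma(\infty)$.
\end{pro}

\begin{pro}\label{bounded-degree}
For each $d\ge2$ there is $c(d)>0$, depending only on $d$, such that $\gamma(d)\ge c(d)\lambda(W)$.
\end{pro}

\begin{theo}\label{descent}
There are universal constants $t_0\ge2$, $c_0>0$ and $C$ such that the following holds. Let $\pi$ be an irreducible representation of $\Ad G$ of degree $t\in[t_0,N^{1/4}]$, with $\lambda(\pi)\le c_0\lambda(\g)$. Then there is $t'\in[2,4^{-6}t]$ such that
\begin{equation}\label{descent-eq}
\gamma(t')+3\gamma(4t)\le4\lambda(\pi)\big(1+C(t')^{-1/4}\big).
\end{equation}
\end{theo}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\ell_k=\gamma(4^k)$ and $\Psi_k=\ell_k+6(\ell_k-\ell_{k+1})$, so that $\ell_k\le\Psi_k\le7\ell_k$. Fix $k_0$ with $4^{k_0-6}\ge t_0$. Suppose that $k\ge k_0$, $4^k\le N^{1/4}$ and $\ell_k\le c_0\lambda(\g)$. Then there is $k'\in[1,k-6]$ with
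\[
\ell_{k'}-\ell_k\le3(\ell_k-\ell_{k+1})+C2^{-k'/2}\ell_k .
\]
Indeed, if $\ell_{k-6}=\ell_k$, take $k'=k-6$. Otherwise apply Theorem~\ref{descent} to a representation attaining $\ell_k$, and take $k'=\lceil\log_4t'\rceil$.

One of the six indices $j\in[k',k'+5]$ satisfies $6(\ell_j-\ell_{j+1})\le\ell_{k'}-\ell_k$. For this $j<k$,
\[
\Psi_j\le\ell_k+2(\ell_{k'}-\ell_k)\le\big(1+C2^{-j/2}\big)\Psi_k .
\]
By Proposition~\ref{log-degree}, we can start from an index with $4^k\le N^{1/4}$ and $\Psi_k\le C\gamma(\infty)$. We iterate until $k<k_0$ or $\ell_k>c_0\lambda(\g)$. Since $\prod_j(1+C2^{-j/2})$ converges, we still have $\ell_k\le C\gamma(\infty)$ at that point. In the first case $\ell_k\ge c\lambda(W)$ by Proposition~\ref{bounded-degree}, and in the second case because $\lambda(\g)\ge\lambda(W)$. This proves \eqref{goal}.
\end{proof}

\section{Trace inequalities}\label{s.trace}

\subsection{Functions of matrices}

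\begin{lem}\label{SV}
Let $H$ be a Hermitian operator on a representation, let $\phi$ be a real Lipschitz function, and let $\psi'=(\phi')^2$. Then $\E(\phi(H))\le\E(H,\psi(H))$, and the same holds for $\E_0$.
\end{lem}

\begin{proof}
Write $H=\sum x_iP_i$ and $H'=gHg^{-1}=\sum x_iP_i'$ for the spectral decompositions. For any real functions $a,b$,
\[
\Tr\big[(a(H)-a(H'))(b(H)-b(H'))\big]=\sum_{i,j}(a(x_i)-a(x_j))(b(x_i)-b(x_j))\Tr(P_iP_j').
\]
The weights $\Tr(P_iP_j')$ are nonnegative, and $(\phi(x)-\phi(y))^2\le(x-y)(\psi(x)-\psi(y))$ by Cauchy--Schwarz. Now use \eqref{E-form} and its polarization.
\end{proof}

\begin{cor}\label{reflection}
Let $F$ be a linear map between two representations, with $LF=\lambda F$ and singular values $x_i$. If $\phi$ is Lipschitz on $[0,\infty)$ and $\phi(0)=0$, then
\[
\E\big(\phi(\sqrt{FF^*})\big)+\E\big(\phi(\sqrt{F^*F})\big)\le2\lambda\sum_ix_i\int_0^{x_i}(\phi')^2 .
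\]
\end{cor}

\begin{proof}
Apply Lemma~\ref{SV} to the function $\phi(|x|)$, with $\psi$ odd, and to $H=\left(\begin{smallmatrix}0&F\\F^*&0\end{smallmatrix}\right)$. Since $LH=\lambda H$, the right side is $\lambda\Tr(H\psi(H))$.
\end{proof}

\begin{cor}\label{debruijn}
Let $u\ge0$ be an operator on a representation, and $u_s=e^{-s\Delta_0}u$. For Lipschitz $\phi$,
\[
\int_0^\infty\E_0(\phi(u_s))\,ds\le\Tr u\int_0^\infty(\phi')^2 .
\]
\end{cor}

\begin{proof}
Let $\Theta''=(\phi')^2$ with $\Theta(0)=\Theta'(0)=0$. Lemma~\ref{SV} gives $\E_0(\phi(u_s))\le-\frac d{ds}\Tr\Theta(u_s)$, and $0\le\Theta(y)\le y\int_0^\infty(\phi')^2$.
\end{proof}

\subsection{Moments in an irreducible representation}

\begin{lem}\label{moments}
There is $m_0\in(0,1/4)$ with the following property. Let $\pi$ be irreducible and nontrivial, let $Y$ be minimal, and suppose $m=\kappa(\pi)|Y|^2/n\le m_0$. Then $Z=-i\pi(Y)$ satisfies
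\begin{equation}\label{moments-eq}
\tr(1-\cos Z)\ge cm,\qquad\frac{\tr Z^{2j}}{(2j)!}\le C4^{-j}m+(Cj)^{Cj}m^2\quad(j\ge2).
\end{equation}
\end{lem}

\begin{proof}
Put $t=|\pi|$, $r=|Y|^2/n$ and $x=e^Y$, so that $tr\le4m$. Let $v=\bigotimes v_i$ be as in Lemma~\ref{facts}(2), and let $g$ be Haar distributed. Write $\langle O\rangle_g=\langle Ogv,gv\rangle$, so that $\tr O=\EE\langle O\rangle_g$. Let $P_i$ be the projection onto the span of the factors of $v_i$. Let $Z_i$ be the Hermitian operator $-\sqrt{-1}\Ad_g^{-1}Y$ on the corresponding space $V$ or $\overline V$. Define
\[
a=\sum_i\Tr(P_iZ_i),\qquad q=\sum_i\Tr(P_iZ_i^2),\qquad q'=\sum_i\|(I-P_i)g^{-1}xgP_i\|_{\mathrm{HS}}^2 .
\]
Then $q'\le q$ and $\EE q=t\kappa(V)r\le4m$. In the state $gv$, the operator $Z$ has mean $a$ and variance at most $q$. Hence $\EE a^2\le m\le\EE a^2+\EE q$.

The functions $a,q,q'$ have degree at most four in the entries of $g$ and $\bar g$, so they involve only representations with $\kappa\le16$. By \cite{BE}, $e^{-s\Delta_0}$ is a contraction from $L^2(G)$ to $L^p(G)$ when $e^{s/2}\ge p-1$. Together with H\"older's inequality, this shows that each of the three satisfies
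\begin{equation}\label{hyper}
\|\cdot\|_{L^p}\le Cp^C\|\cdot\|_{L^1}\qquad(p\ge2).
\end{equation}

We claim that $\EE q'\ge c\,\EE q$. The $i$th term of $q'$ is $\frac12\|[g^{-1}xg,P_i]\|_{\mathrm{HS}}^2$. The component of $P_i$ in $\g_{\mathbb C}$ has squared norm at least $k_i/2$. Therefore $\EE q'\ge\frac t2(1-\tr\Ad x)$. The character of $\Ad$ is $|\Tr_Vx|^2-1$ or $\frac12((\Tr_Vx)^2\mp\Tr_Vx^2)$, whence
\[
1-\tr\Ad x=1-|\tr_Vx|^2+O(r/N).
\]
Since $Y$ is traceless and has norm at most $4$, we have $1-Cr\le\operatorname{Re}\tr_Vx\le1-cr$ and $|\operatorname{Im}\tr_Vx|\le Cr$. The claim follows for small $m_0$.

For any matrix $M$, the coefficient of $\bigwedge^{k_i}M$ at $v_i$ is the determinant of $P_iMP_i$ on the range of $P_i$. So $|\langle e^{iZ}\rangle_g|\le e^{-q'/2}$. Using \eqref{hyper}, for small $m_0$ we obtain the two bounds
\begin{align*}
\tr(1-\cos Z)&\ge\EE(1-e^{-q'/2})\ge c\,\EE q,\\
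\tr(1-\cos Z)&\ge\EE(1-\cos a)-\tfrac12\EE q\ge\tfrac14\EE a^2-\tfrac12\EE q .
\end{align*}
Together they give the first inequality in \eqref{moments-eq}.

For positive matrices $\log\det M\le\Tr(M-I)$. Hence $\langle e^{\theta(Z-a)}\rangle_g\le e^{C\theta^2q}$ for real $|\theta|\le4$. Take $\theta=\pm4$ if $q\le1$, and $\theta=\pm q^{-1/2}$ otherwise. This gives
\[
\langle(Z-a)^{2j}\rangle_g/(2j)!\le C16^{-j}q+Cq^j .
\]
The second inequality follows from $Z^{2j}\le4^j((Z-a)^{2j}+a^{2j})$ and \eqref{hyper}.
\end{proof}

\section{Logarithmic and bounded degrees}\label{s.ends}

\begin{proof}[Proof of Proposition~\ref{log-degree}]
Let $\pi$ be a nontrivial irreducible representation of $\Ad G$, and $f$ a unit eigenvector with eigenvalue $\lambda=\lambda(\pi)$. Write $\langle O\rangle=\langle Of,f\rangle$ and $\|O\|_p=(\tr|O|^p)^{1/p}$. Since $f=e^{\lambda s}\EE g_sf$, Jensen's inequality gives
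\begin{equation}\label{subsolution}
\langle O\rangle\le e^{2\lambda s}\langle e^{-sL}O\rangle\qquad\text{for }O\ge0 ,
\end{equation}
where $e^{-sL}$ acts on $\End(V_\pi)$.

For even $j$, the polynomial $P(z)=1+\sum_{i=0}^j(-1)^iz^{2i}/(2i)!$ satisfies
\[
1+\cos z\le P(z)\le1+\cos z+z^{2j}/(2j)! .
\]
In \eqref{moments-eq}, fix $j$ large and then $m$ small, so that $\tr P(Z)\le2-3c_1$ for a universal $c_1>0$. We may assume that $\lambda/\lambda(\g)$ is small, as $\gamma(2)\le\lambda(\g)$. Lemma~\ref{path} then provides $Y$ with this value of $m$ such that $O_0=P(Z)$ satisfies
\begin{equation}\label{O0}
O_0\ge0,\qquad\tr O_0\le2-3c_1,\qquad\langle O_0\rangle\ge2-c_1,\qquad\|O_0\|_p\le(Cp)^C .
\end{equation}

Let $K$ be the least integer with $2^K\ge\log(n^2+1)$, and put $\gamma=\gamma(4j2^K)$. For a large universal constant $A\ge2j$, define
\[
s_k=2A4^k/\gamma,\qquad B_k=e^{-s_kL}O_k-\tr O_k,\qquad O_{k+1}=B_k^2 .
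\]
The operator $O_k$ is a polynomial of degree at most $2j2^k$ in elements of $\pi(\g)$. So it lies in the constituents of $\End(V_\pi)$ of degree at most $4j2^k$. From $4\|O_{k+1}\|_p\le(4\|O_k\|_{2p})^2$ we get $\|O_k\|_2\le(4\|O_0\|_{2^{k+1}})^{2^k}\le e^{A4^k}$. Therefore
\[
\|B_k\|_2\le e^{-\gamma s_k}\|O_k\|_2\le e^{-A4^k}\qquad(k\le K).
\]

Suppose $\lambda\le\gamma/32$. We show by downward induction that $|\langle B_k\rangle|\le e^{-A4^k/2}$. The function $g\mapsto\langle B_Kgf,gf\rangle$ has $L^2$ norm at most $\|B_K\|_2$. It is a polynomial of degree at most $2j2^K$ in the entries of $\Ad g$. These polynomials form a translation-invariant space of dimension $D\le(n^2+1)^{2j2^K}\le e^{A4^K}$, on which $\|\cdot\|_{L^\infty}\le\sqrt D\|\cdot\|_{L^2}$. This settles $k=K$. For $k<K$, \eqref{subsolution} gives
\[
\langle B_k\rangle^2\le\langle O_{k+1}\rangle\le e^{2\lambda s_{k+1}}\big(\|B_k\|_2^2+\langle B_{k+1}\rangle\big)\le2e^{A4^k/2}e^{-2A4^k}\le e^{-A4^k}.
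\]

One more use of \eqref{subsolution}, with \eqref{O0}, yields
\[
2-c_1\le e^{4A\lambda/\gamma}\big(2-3c_1+e^{-A/2}\big).
\]
For $e^{-A/2}\le c_1$, this forces $\lambda\ge c\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bounded-degree}]
Let $\pi$ attain $\gamma(d)$, and let $f$ be a unit eigenvector with eigenvalue $\lambda=\lambda(\pi)$. Embed $V_\pi$ in traceless tensors with $t\le d$ factors. Let $\rho$ be the reduced state of $f$ on one or two factors, and $\bar\rho$ its average over $G$.

Corollary~\ref{reflection} with $\phi(x)=x$ gives $\E(\sqrt\rho)\le2\lambda$. The representation containing $\sqrt\rho$ embeds in $W$, so $\|g\sqrt\rho\,g^{-1}-\sqrt\rho\|_{\mathrm{HS}}^2\le8\lambda/\lambda(W)$ for every $g$. By Cauchy--Schwarz and averaging,
\begin{equation}\label{two-body}
\Tr|\rho-\bar\rho|\le C\sqrt{\lambda/\lambda(W)}.
\end{equation}
In the case of two factors, $\bar\rho$ kills the invariant vectors, so $\bar\rho\le3N^{-2}I$ by Lemma~\ref{facts}(3).

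For real numbers $|y_a|\le4$, we have
\begin{equation}\label{pointwise}
1-\cos\Big(\sum_ay_a\Big)\ge\frac1{50}\Big(\sum_ay_a\Big)^2-d^6\sum_{a<b}y_a^2y_b^2 .
\end{equation}
Indeed, if $|\sum y_a|\le5$, the last term is not needed. Otherwise two of the $|y_a|$ exceed $1/d$, and the right side is negative.

Take $Y$ from Lemma~\ref{path}, and substitute for $y_a$ the operator $-iY$ on the $a$th factor. In the invariant state of $V_\pi$, the right side of \eqref{pointwise} has expectation at least $r/200-3d^8r^2$, by \eqref{second-moment}. Fix $r=r(d)$ making this positive. Each term on the right involves at most two factors. So by \eqref{two-body}, its expectation in $f$ is at least $c(d)-C(d)\sqrt{\lambda/\lambda(W)}$. The left side has expectation at most $\varepsilon^2/2$ in $f$. For $\varepsilon=\varepsilon(d)$ small, this is impossible if $\lambda/\lambda(W)$ is small enough.
\end{proof}

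\section{Discarding tensor factors}\label{s.discard}

We now show that an eigenvector with a small eigenvalue can still be distinguished from the invariant state after most of its factors are discarded.

\begin{pro}\label{visible}
There are universal constants $t_0,c_0,s_0,\delta>0$ such that the following holds. Let $\pi$ be an irreducible representation of $\Ad G$ of degree $t\in[t_0,N^{1/4}]$. Let $f\in V_\pi$ be a unit eigenvector with eigenvalue at most $c_0\lambda(\g)$. Then there are irreducible representations $\alpha,\beta$ with
\[
|\alpha|\le4^{-7}t,\qquad\dim\alpha\le\dim\beta,
\]
and an isometric intertwiner $J:V_\pi\to V_\alpha\otimes V_\beta$, such that the reduced state $\rho_\alpha$ of $Jf$ on $V_\alpha$ satisfies
\[
\Tr\big|e^{-s_0\Delta_0}\rho_\alpha-I/\dim\alpha\big|\ge\delta .
\]
\end{pro}

\begin{proof}
Embed $V_\pi$ in the traceless tensors of $V_1\otimes\dots\otimes V_t$, and let $\bar\rho$ be the invariant state of $V_\pi$. By Lemmas~\ref{path} and~\ref{moments}, if $c_0$ is small, there is $x=e^Y$ with $r=|Y|^2/n\le1/t$ and
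\begin{equation}\label{signal}
\big|\Tr[(ff^*-\bar\rho)\pi(x)]\big|\ge c_2 ,
\end{equation}
where $c_2>0$ is universal. Let $x_a$ denote $x$ acting on the $a$th factor. For a function $\phi$ on the unit circle, put
\[
\Pi(\phi)=\bigotimes_a\phi(x_a),\qquad D_s(\phi)=\Tr\big[(e^{-s\Delta_0}(ff^*)-\bar\rho)\,\Pi(\phi)\big].
\]

\emph{Step 1: a random splitting.} Let $p=4^{-8}$, and let $A$ contain each index independently with probability $p$. Decompose the traceless tensors in the factors of $A$ into orthogonal irreducible subspaces $V_\alpha$. Likewise decompose the product of the other factors into subspaces $V_\beta$. By Schur's lemma, the projection of $V_\pi$ to $V_\alpha\otimes V_\beta$ is $\sqrt{p_{\alpha\beta}}\,J$, with $J$ an isometric intertwiner and $\sum p_{\alpha\beta}=1$. Given $A$, choose $(\alpha,\beta)$ with these probabilities, and set
\[
\delta_s=\EE\Tr\big|e^{-s\Delta_0}\rho_\alpha-I/\dim\alpha\big| .
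\]
We have $\Pi(1-p+p\psi)=\EE\bigotimes_{a\in A}\psi(x_a)$. The compression of $\bigotimes_{a\in A}\psi(x_a)$ to the traceless tensors commutes with permutations of equal factors. By Lemma~\ref{facts}(5), it preserves each $V_\alpha$. Hence
\begin{equation}\label{thinning}
|D_s(1-p+p\psi)|\le\delta_s\qquad\text{whenever }|\psi|\le1 .
\end{equation}

\emph{Step 2: the effect of the heat flow.} Define two families of functions by
\[
\phi_\zeta(z)=1-\frac{1-z}{1+\zeta(1-z)},\qquad\eta_\zeta(z)=e^{-\zeta|1-z|^2}.
\]
For $y\ne0$, the condition $|1-y|\le1$ is equivalent to $\operatorname{Re}(1/y)\ge1/2$. For $z\ne1$ on the unit circle, $\operatorname{Re}(1-\phi_\zeta(z))^{-1}=\frac12+\operatorname{Re}\zeta$. Thus $|\phi_\zeta|\le1$ for $\operatorname{Re}\zeta\ge0$.

Let $\phi$ be either $\phi_\zeta$ with $\zeta\in[1/p,2/p]$, or $\eta_\zeta$ with $\zeta\in[0,p/4]$. For $0\le s\le\log2$, the function $\phi^s=1+e^s(\phi-1)$ has the form $1-p+p\psi$ with $|\psi|\le1$. We claim that $|\frac d{ds}D_s(\phi^s)|\le C$. By \eqref{thinning}, this gives
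\begin{equation}\label{heat-bound}
|D_0(\phi)|\le\delta_s+Cs .
\end{equation}

To prove the claim, put $w_a=\phi^s(x_a)$ and $d_a=w_a-I$. Then $\|w_a\|\le1$, and since $Y$ is traceless, $|\tr d_a|+\tr(d_ad_a^*)\le Cr$. It suffices to bound the expectation of $(\partial_s-\Delta_0)\bigotimes w_a$ in each unit vector $\xi\in V_\pi$. This operator equals
\[
\sum_a(d_a-\Delta_0w_a)\prod_{b\ne a}w_b+\sum_{a\ne b}\Big(\sum_e[e,w_a]\otimes[e,w_b]\Big)\prod_{k\ne a,b}w_k .
\]
By Lemma~\ref{facts}(3), $\|d_a-\Delta_0w_a\|\le|\tr d_a|+C\|w_a\|_{\mathrm{HS}}/N$. So the first sum has norm at most $Ct(r+N^{-1/2})\le C$.

By the same lemma, $\Omega=\sum_ee\otimes e$ equals $\kappa(V)E_{ab}+O(1/N)$ on $V_a\otimes V_b$. Moreover
\[
\sum_e[e,w_a]\otimes[e,w_b]=\Omega w_aw_b+w_aw_b\Omega-w_b\Omega w_a-w_a\Omega w_b .
\]
Since $E_{ab}\xi=0$, the second sum has expectation of modulus at most
\[
Ct^2/N+C\sum_{a\ne b}\|E_{ab}d_a\xi\|\,\|E_{ab}d_b^*\xi\| .
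\]
A nonzero $E_{ab}$ projects onto a vector whose reduced states are $I/N$. So for an operator $M$ on $V_a$, we have $\|E_{ab}ME_{ab}\|\le|\tr M|$, and $\|E_{ab}ME_{ab'}\|\le\|M\|/N$ when $b'\ne b$. Therefore
\[
\sum_b\|E_{ab}d_a\xi\|^2\le\max_b\sum_{b'}\|E_{ab}d_ad_a^*E_{ab'}\|\le Cr+4t/N ,
\]
and similarly with $d_a^*$. Summing over $a$ proves the claim.

\emph{Step 3: analytic continuation.} Let $S=\sum_a|I-x_a|^2$, so that $\Tr(\bar\rho S)\le tr\le1$ and $\Pi(\eta_\zeta)=e^{-\zeta S}$. For real $\zeta\ge0$ we have $|\phi_\zeta(z)-z|\le\zeta|1-z|^2$. All the operators involved are normal and commute, so
\[
\Big|\Pi(\phi_\zeta)-\bigotimes_ax_a\Big|\le\min(2,\zeta S)\le3(1-e^{-\zeta S}).
\]
With \eqref{signal}, this gives
\[
c_2\le|D_0(\phi_\zeta)|+3|D_0(\eta_\zeta)|+6\zeta .
\]
We use this at $\zeta_0=\min(p/4,c_2/12)$. The function $\zeta\mapsto D_0(\phi_\zeta)$ is holomorphic and bounded by $2$ in the right half-plane. By Montel's theorem, such functions are uniformly small at $\zeta_0$ if they are small enough on $[1/p,2/p]$. Hence \eqref{heat-bound} forces $\delta_s+Cs\ge c$. We can therefore fix universal $s_0,\delta>0$ with $\delta_{s_0}\ge2\delta$.

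\emph{Step 4: choice of $\alpha$ and $\beta$.} The event $|A|>2pt$ has probability at most $1/(pt)$. For $t_0$ large, some outcome thus has $|A|\le2pt$ and trace distance at least $\delta$. For this outcome, $|\alpha|\le|A|\le4^{-7}t$ and $t\ge|\beta|\ge t-|A|\ge2|A|$. Lemma~\ref{facts}(4) gives $\dim\beta\ge N^{|A|}\ge\dim\alpha$.
\end{proof}

\section{Lowering the degree}\label{s.descent}

\begin{proof}[Proof of Theorem~\ref{descent}]
Let $f$ be a unit eigenvector with eigenvalue $\lambda=\lambda(\pi)$, and take $\alpha,\beta,J$ from Proposition~\ref{visible}. Put $\tau=\Tr/\dim\alpha$. In this proof, the Hilbert--Schmidt norm $\|\cdot\|_2$ and the forms $\E,\E_0$ on operators are computed with $\tau$. The operators
\[
u_s=(\dim\alpha)\,e^{-s\Delta_0}\rho_\alpha
\]
satisfy $\tau(u_s)=1$. Since the heat flow contracts the trace norm, $\tau|u_s-I|\ge\delta$ for all $s\le s_0$.

\emph{Step 1: $u_s$ comes from an eigenvector.} Let $K=\overline V_\alpha\otimes V_\pi$. We claim that for each $s$ there is $F:\overline K\to V_\alpha$ such that
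\begin{equation}\label{dilation}
LF=\lambda F,\qquad FF^*=u_s,\qquad\int_GgF^*Fg^{-1}\,dg\le I .
\end{equation}
Define $\Phi_s(O)=e^{-s\Delta_0}\Tr_{V_\beta}(JOJ^*)$ for $O\in\End(V_\pi)$. Let $\omega\in V_\pi\otimes\overline V_\pi$ be a unit invariant vector. Then $Q_s=(\Phi_s\otimes\mathrm{id})(\omega\omega^*)$ is an invariant state on $V_\alpha\otimes\overline V_\pi$. The states $Q_0$ and $I/\dim\beta$ are complementary reduced states of the invariant vector $(J\otimes I)\omega$, so they have the same nonzero eigenvalues. As $Q_s$ is an average of unitary conjugates of $Q_0$, we get $\|Q_s\|\le1/\dim\beta$.

View $\sqrt{Q_s}$ as a unit invariant vector in $V_\alpha\otimes\overline V_\pi\otimes K$. By Schur's lemma it equals $(J'\otimes I)\omega$ for an isometric intertwiner $J':V_\pi\to V_\alpha\otimes K$. Since $Q_s$ determines $\Phi_s$, the reduced state of $J'f$ on $V_\alpha$ is $\Phi_s(ff^*)$. Its reduced state on $K$, averaged over $G$, is the reduced state of the vector $\sqrt{Q_s}$ on $K$. The latter has norm $\|Q_s\|\le1/\dim\alpha$. So $F=\sqrt{\dim\alpha}\,J'f$ satisfies \eqref{dilation}.

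\emph{Step 2: cutoffs and the choice of $s$.} Fix a universal $R_0\ge8$ such that $e^{-2R}\le\delta/(2R^2)$ for all $R\ge R_0$. Increase $t_0$ so that $t_0\ge R_0^4$. Let $R$ range over the numbers $2^jR_0\le t^{1/4}$, $j\ge0$, and let $R_*$ be the largest of them.

Choose functions $0\le\chi_R\le1$ with $|\chi_R'|\le1/R$, as follows. For $R<R_*$, the function $\chi_R$ equals $1$ on $[2R,4R]$ and vanishes outside $[R,5R]$. For $R=R_*$, it equals $1$ on $[2R,\infty)$ and vanishes below $R$. With $b=e^{4R_0}$, set
\[
\varphi_R(y)=\sqrt y\,\chi_R(\log\sqrt y),\qquad\varphi_0(y)=\min(y,b).
\]
Then $\int(\varphi_R')^2\le8R$ for $R<R_*$, and $\int(\varphi_0')^2=b$. By Corollary~\ref{debruijn}, the function
\[
s\longmapsto\E_0(\varphi_0(u_s))+\sum_{R<R_*}R^{-2}\E_0(\varphi_R(u_s))
\]
has integral at most $C$. So there is $s\in[0,s_0]$ such that $u=u_s$ satisfies
\begin{equation}\label{casimir}
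\E_0(\varphi_0(u))\le C,\qquad\E_0(\varphi_R(u))\le CR^2\quad(R<R_*).
\end{equation}
Take $F$ as in \eqref{dilation} for this $s$, and put $u'=F^*F$. There are now two cases.

\emph{Step 3: the case $\tau(u\mathbf 1_{\{u>b\}})\le\delta/4$.} Let $h=\varphi_0(u)-\tau(\varphi_0(u))I$. Then $\|h\|_2\ge\tau|h|\ge\delta/2$. Corollary~\ref{reflection}, with $\phi(x)=\min(x^2,b)$, gives $\E(h)\le8b\lambda$. By \eqref{casimir}, Markov's inequality and Lemma~\ref{facts}(2), at least half of $\|h\|_2^2$ lies in constituents of degree at most a universal constant $t'$. Hence $\gamma(t')\le C\lambda$. Since $\gamma(4t)\le\lambda$, this implies \eqref{descent-eq}, once $t_0$ and $C$ are large enough.

\emph{Step 4: the case $\tau(u\mathbf 1_{\{u>b\}})>\delta/4$.} The sets $\{\chi_R=1\}$ cover $[2R_0,\infty)$, and $\sum1/R\le1/4$. So for some $R$,
\[
M:=\|\varphi_R(u)\|_2^2=\|\varphi_R(u')\|_2^2\ge\delta/R .
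\]
Apply Corollary~\ref{reflection} with $\phi(x)=x\chi_R(\log x)$. We have
\[
\phi'(x)^2=\frac d{dx}\big(x\chi_R(\log x)^2\big)+\chi_R'(\log x)^2 ,
\]
so $x\int_0^x(\phi')^2\le\phi(x)^2+x^2/R^2$. It follows that
\begin{equation}\label{energy}
\E(\varphi_R(u))+\E(\varphi_R(u'))\le2\lambda(M+R^{-2}).
\end{equation}

Next we remove the invariant parts. We have $0\le\varphi_R(y)\le e^{-R}y$, and the $G$-averages of $u$ and $u'$ are at most $I$. So the $G$-averages of $\varphi_R(u)$ and $\varphi_R(u')$ have operator norm and $\tau$-trace at most $e^{-R}$. Let $h$ and $h'$ be what remains after subtracting these averages. Then
\[
\|h\|_2^2,\ \|h'\|_2^2\ge M-e^{-2R}\ge M\Big(1-\frac1{2R}\Big).
\]

Both $\End(V_\alpha)$ and $\End(\overline K)$ are representations of $\Ad G$ whose constituents have degree at most $4t$. In particular $\E(h')\ge\gamma(4t)\|h'\|_2^2$. We claim that at least half of $\|h\|_2^2$ lies in degrees at most some $t'\le\min(4^{-6}t,CR^4)$. If $R=R_*$, take $t'=4^{-6}t$, which bounds all degrees in $\End(V_\alpha)$. If $R<R_*$, then \eqref{casimir} gives $\E_0(h)\le CR^3\|h\|_2^2$. We may then take $t'=CR^3\le Ct^{3/4}$, which is at most $4^{-6}t$ for $t_0$ large. In both cases
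\[
\E(h)\ge\tfrac12\big(\gamma(t')+\gamma(4t)\big)\|h\|_2^2 .
\]
Inserting these bounds in \eqref{energy}, we obtain
\[
\tfrac12\big(\gamma(t')+3\gamma(4t)\big)\Big(1-\frac1{2R}\Big)\le2\lambda\Big(1+\frac1{\delta R}\Big).
\]
Since $1/R\le C(t')^{-1/4}$, this is \eqref{descent-eq}.
\end{proof}

\section{Consequences and applications}\label{s.consequences}

We begin with homogeneous spaces. Let $G$ be compact and simple, and let $K$ be a proper closed connected subgroup. The Laplacian of a $G$-invariant metric on $G/K$ is $L_0=-\sum X_i^2$, where the $X_i$ form an orthonormal basis of an $\Ad K$-invariant complement of $\mathfrak k$. It commutes with $K$. Let $\lambda^K(\sigma)$ be its least eigenvalue on those $K$-invariant vectors of $\sigma$ which are orthogonal to the $G$-invariant ones. The spectral gap $\lambda_1(G/K)$ is the infimum of these numbers.

\begin{cor}
With the constant of Theorem~\ref{main}, every invariant metric on $G/K$ satisfies
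\[
c\lambda^K(W)\le\lambda_1(G/K)\le\lambda^K(W).
\]
\end{cor}

\begin{proof}
For $L=L_0+w(I-P_K)$, we have $\min(w,\lambda^K(\sigma))\le\lambda(\sigma)\le\lambda^K(\sigma)$. Apply Theorem~\ref{main} and let $w\to\infty$.
\end{proof}

Next, let $\mu$ be a finite convex combination of Haar measures on closed connected subgroups of $\operatorname{U}(N)$. One example is a step of a random circuit, in which a Haar distributed gate is applied to a random edge of an arbitrary weighted hypergraph. Put
\[
\operatorname{gap}_t(\mu)=1-\Big\|\int U^{\otimes t}\otimes\overline U^{\otimes t}\,d\mu(U)-\int U^{\otimes t}\otimes\overline U^{\otimes t}\,dU\Big\| .
\]

\begin{cor}
For all $N$, all such $\mu$, and all $t\ge2$,
\[
c\operatorname{gap}_2(\mu)\le\operatorname{gap}_t(\mu)\le\operatorname{gap}_2(\mu).
\]
\end{cor}

\begin{proof}
The first integral is a nonnegative operator, equal to $I-L$ with $L$ as in \eqref{L-def}. Thus $\operatorname{gap}_t(\mu)=\lambda(\End(V^{\otimes t}))$. This is a representation of the adjoint group containing $W$, so \eqref{goal} applies.
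\end{proof}

By \cite{BHH}, a measure for which the norm above is at most $\varepsilon N^{-2t}$ is an approximate unitary $t$-design with relative error $\varepsilon$. So for every architecture, such a design is reached after
\[
C\,\frac{t\log N+\log(1/\varepsilon)}{\operatorname{gap}_2(\mu)}
\]
steps, a number which is linear in $t$.

Finally, two bounded vector fields suffice to produce a uniform gap on the whole family of special unitary groups.

\begin{cor}
Let $U_1,U_2$ be independent Haar distributed elements of $\operatorname{U}(N)$. Let $X_i$ be the traceless part of the principal logarithm of $U_i$, so that $\|X_i\|\le2\pi$. With probability tending to one as $N\to\infty$, the operator $-X_1^2-X_2^2$ on $L^2(\SU(N))$ has spectral gap at least a universal positive constant.
\end{cor}

\begin{proof}
Bordenave and Collins \cite{BC} proved that the operators $U_i^{\otimes2}\otimes\overline U_i^{\otimes2}$, restricted to the complement of the invariants, are strongly asymptotically free. In particular, the norm of the sum of these two operators and their adjoints tends to $2\sqrt3$ in probability. Since $\|U_if-f\|\le\|X_if\|$ for $f\in W$, we get $\lambda(W)\ge4-2\sqrt3-o(1)$. Now apply Theorem~\ref{main}.
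\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} G.~Alon and D.~Puder, \emph{Aldous-type spectral gaps in unitary groups}, preprint, 2026.

\bibitem{AY} H.~Araki and S.~Yamagami, \emph{An inequality for Hilbert--Schmidt norm}, Comm. Math. Phys. \textbf{81} (1981), 89--96.

\bibitem{BH} T.~Baer and J.~Haah, \emph{Random unitary circuits with constant spectral gap}, arXiv:2607.20919.

\bibitem{BE} D.~Bakry and M.~\'Emery, \emph{Diffusions hypercontractives}, S\'eminaire de probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985, 177--206.

\bibitem{BC} C.~Bordenave and B.~Collins, \emph{Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations}, Invent. Math. \textbf{237} (2024), 221--273.

\bibitem{BHH} F.~G.~S.~L. Brand\~ao, A.~W. Harrow and M.~Horodecki, \emph{Local random quantum circuits are approximate polynomial-designs}, Comm. Math. Phys. \textbf{346} (2016), 397--434.

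\bibitem{CLR} P.~Caputo, T.~M. Liggett and T.~Richthammer, \emph{Proof of Aldous' spectral gap conjecture}, J. Amer. Math. Soc. \textbf{23} (2010), 831--851.

\bibitem{CCL} E.~A. Carlen, M.~C. Carvalho and M.~Loss, \emph{Determination of the spectral gap for Kac's master equation and related stochastic evolution}, Acta Math. \textbf{191} (2003), 1--54.

\bibitem{CHH} C.-F. Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan, \emph{Incompressibility and spectral gaps of random circuits}, arXiv:2406.07478.

\bibitem{EGS1} N.~Eldredge, M.~Gordina and L.~Saloff-Coste, \emph{Left-invariant geometries on $\SU(2)$ are uniformly doubling}, Geom. Funct. Anal. \textbf{28} (2018), 1321--1367.

\bibitem{EGS2} N.~Eldredge, M.~Gordina and L.~Saloff-Coste, \emph{Uniform doubling for abelian products with $\SU(2)$}, arXiv:2412.17102.

\bibitem{GW} R.~Goodman and N.~R. Wallach, \emph{Symmetry, representations, and invariants}, Grad. Texts in Math. 255, Springer, 2009.

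\bibitem{Lau1} E.~A. Lauret, \emph{The smallest Laplace eigenvalue of homogeneous 3-spheres}, Bull. Lond. Math. Soc. \textbf{51} (2019), 49--69.

\bibitem{Lau2} E.~A. Lauret, \emph{On the smallest Laplace eigenvalue for naturally reductive metrics on compact simple Lie groups}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3375--3380.

\bibitem{Li} P.~Li, \emph{Eigenvalue estimates on homogeneous manifolds}, Comment. Math. Helv. \textbf{55} (1980), 347--363.

\bibitem{Mas} D.~K. Maslen, \emph{The eigenvalues of Kac's master equation}, Math. Z. \textbf{243} (2003), 291--331.

\bibitem{MS} A.~Moitra and M.~Saks, \emph{A polynomial time algorithm for lossy population recovery}, Proc. 54th IEEE Symposium on Foundations of Computer Science, 2013, 110--116.

\bibitem{Sou} N.~P. Souris, \emph{Uniform doubling on compact homogeneous spaces with cyclic Lie brackets}, arXiv:2609.06765.

\bibitem{WY} E.~P. Wigner and M.~M. Yanase, \emph{Information contents of distributions}, Proc. Nat. Acad. Sci. U.S.A. \textbf{49} (1963), 910--918.

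\bibitem{ZZ} R.~Zeier and Z.~Zimbor\'as, \emph{On squares of representations of compact Lie algebras}, J. Math. Phys. \textbf{56} (2015), 081702.

\end{thebibliography}

\end{document}
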